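\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{assumption}{Assumption (H)}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\BMO}{\mathrm{BMO}}
\renewcommand{\d}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\allowdisplaybreaks
\title[Nonlocal drift-diffusion equations]{Aronson bounds and Harnack estimates for nonlocal drift-diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

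\begin{abstract}
We prove matching upper and lower bounds for the fundamental solution of nonlocal parabolic equations with measurable kernels and divergence-free drifts, together with Harnack estimates that need no waiting time. The drift may have arbitrary size in the largest scale-invariant Besov class, which for the equation of Caffarelli and Vasseur strictly contains $L^\infty_t\BMO_x$. At a fixed scale the estimates persist for supercritical drifts in $L^q_tL^p_x$ if $\frac{2s}{q}+\frac dp<2s$, and they fail if $\frac{2s}{q}+\frac dp>2s$.
\end{abstract}

\maketitle

\section{Introduction}

Aronson \cite{Aro67} showed that the fundamental solution of a uniformly parabolic equation in divergence form lies between two Gaussians, however rough the coefficients are. The same is true for
\[
\partial_t u+b\cdot\nabla u-\Delta u=0,\qquad \dv b=0,
\]
when the drift belongs to the scale-invariant space $L^\infty_t\BMO^{-1}_x$. We refer to Osada \cite{Osa87} and Qian--Xi \cite{QX19}, and to \cite{SSSZ12} for the Harnack inequality. No smallness of $b$ is required.

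The best known nonlocal counterpart of this equation is
\begin{equation}\label{eq:CV}
\partial_t u+b\cdot\nabla u+(-\Delta)^{1/2}u=0,\qquad \dv b=0,\qquad b\in L^\infty_t\BMO_x .
\end{equation}
Caffarelli and Vasseur \cite{CV10} proved that its solutions are H\"older continuous, and deduced global regularity for the critical surface quasi-geostrophic equation. Upper bounds for the fundamental solution were later found by Maekawa--Miura \cite{MM13b} and Nguyen--Nowak--Sire--Weidner \cite{NNSW24}. To our knowledge, a matching lower bound and a Harnack inequality for \eqref{eq:CV} have remained open.

\subsection{Main results}

We prove both, for all orders $2s\in(0,2)$, for measurable kernels, and for a larger class of drifts. Let $d\ge2$ and consider
\begin{equation}\label{eq:main}
\partial_t u+b\cdot\nabla u-\cL_tu=0\quad\text{in }(0,T]\times\R^d,\qquad \dv b=0,
\end{equation}
where
\[
\cL_tu(x)=\mathrm{p.v.}\int_{\R^d}(u(y)-u(x))K(t;x,y)\d y .
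\]
Throughout the paper, $K$ is a measurable function on $\R\times\R^d\times\R^d$ with
\begin{equation}\label{eq:K}
\lambda|x-y|^{-d-2s}\le K(t;x,y)=K(t;y,x)\le\Lambda|x-y|^{-d-2s},\qquad 0<\lambda\le\Lambda .
\end{equation}
For a tempered distribution $b$ and $\gamma<1$ we put
\[
b_r:=e^{r^2\Delta}b,\qquad [b]_\gamma:=\sup_{r>0}r^{1-\gamma}\|\nabla b_r\|_{\infty}.
\]
This is the seminorm of $\dot B^\gamma_{\infty,\infty}$ modulo constants. We call $b$ a \emph{critical drift} if $\dv b=0$, the function $t\mapsto b_1(t,0)$ is integrable, and
\begin{equation}\label{eq:crit}
\big\|[b(\cdot)]_\gamma\big\|_{L^q(0,T)}\le M,\qquad 1<q\le\infty,\qquad \gamma=1-2s+\frac{2s}{q}.
\end{equation}
Condition \eqref{eq:crit} is invariant under the scaling of \eqref{eq:main}. Any translation-invariant seminorm with the homogeneity of $[\cdot]_\gamma$ that controls $|\nabla b_1(0)|$ also controls $[b]_\gamma$. In this sense $\dot B^\gamma_{\infty,\infty}$ is the largest space that can be used in \eqref{eq:crit}. It contains $C^\gamma$ if $\gamma>0$, $\BMO$ if $\gamma=0$, and $\BMO^{\gamma}$ if $\gamma<0$.

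The field $b_r$ is Lipschitz in space. We denote its flow from time $\tau$ to time $t$ by $X^r_{t,\tau}$.

\begin{theorem}[two-sided bounds]\label{thm:kernel}
Let $b$ be a critical drift. For $0\le\tau<T$ and $f\in L^2(\R^d)$, equation \eqref{eq:main} has a unique solution with $u(\tau)=f$ in the sense of Definition \ref{def:sol}. It has the form $u(t,x)=\int\Gamma(t,x;\tau,y)f(y)\d y$. With $r=(t-\tau)^{1/2s}$, we have for a.e.\ $x,y\in\R^d$
\begin{equation}\label{eq:twosided}
\frac{c^{-1}(t-\tau)}{\big(r+|x-X^r_{t,\tau}(y)|\big)^{d+2s}}\le\Gamma(t,x;\tau,y)\le\frac{c\,(t-\tau)}{\big(r+|x-X^r_{t,\tau}(y)|\big)^{d+2s}},
\end{equation}
where $c$ depends only on $\{d,s,\lambda,\Lambda,q,M\}$.
\end{theorem}

Thus a critical drift of any size changes the fractional heat kernel only by a bounded factor and a displacement of its center.

For $b=0$, Liao and Weidner \cite{LW24} showed that global solutions satisfy a Harnack inequality in which the order of the two times is irrelevant. This remains true along the flow.

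\begin{theorem}[time-insensitive Harnack inequality]\label{thm:harnack}
Let $b$ be a critical drift and let $u\ge0$ be a solution on $[\tau,\tau+r^{2s}]\subset[0,T]$. Let $Y$ be an integral curve of $b_r$. Then, for all $t_1,t_2\in[\tau+\frac14r^{2s},\tau+r^{2s}]$ and $t_3\in[\tau,\tau+r^{2s}]$,
\begin{equation}\label{eq:harnack}
c^{-1}\sup_{B_r(Y_{t_1})}u(t_1,\cdot)\le r^{2s}\int_{\R^d}\frac{u(t_3,y)}{(r+|y-Y_{t_3}|)^{d+2s}}\d y\le c\inf_{B_r(Y_{t_2})}u(t_2,\cdot),
\end{equation}
where $c$ depends only on $\{d,s,\lambda,\Lambda,q,M\}$.
\end{theorem}

Our proofs use no regularity theory, and H\"older continuity is obtained as a consequence.

\begin{theorem}[H\"older estimate]\label{thm:holder}
Let $b$ be a critical drift, let $u$ be a solution on $[\tau,t]\subset[0,T]$, and let $r=(t-\tau)^{1/2s}$. Let $Y$ be an integral curve of $b_r$. Then, for a.e.\ $x,x'\in B_r(Y_t)$,
\[
|u(t,x)-u(t,x')|\le c\Big(\frac{|x-x'|}{r}\Big)^\alpha r^{2s}\int_{\R^d}\frac{|u(\tau,y)|}{(r+|y-Y_\tau|)^{d+2s}}\d y,
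\]
where $c$ and $\alpha\in(0,1)$ depend only on $\{d,s,\lambda,\Lambda,q,M\}$. In particular, $[u(t)]_{C^\alpha(\R^d)}\le c\,r^{-\alpha-d/2}\|u(\tau)\|_{2}$.
\end{theorem}

For $s=\frac12$ and $q=\infty$, this extends the theorem of \cite{CV10} from $\BMO$ to $\dot B^0_{\infty,\infty}$. For $s>\frac12$, Delgadino and Smith \cite{DS18} proved an a priori H\"older estimate for drifts in $L^q_t\BMO^\gamma_x$ with $q>2$ and $\gamma<0$. Theorem \ref{thm:holder} enlarges the space and allows every $q>1$.

\subsection{Extension to supercritical drifts}

The space $L^q_tL^p_x$ is scale-invariant if $\frac{2s}q+\frac dp=2s-1$. For supercritical drifts continuity can be lost, as shown by Silvestre, Vicol and Zlato\v{s} \cite{SVZ13}. The two-sided bounds nevertheless survive up to one full derivative beyond scaling. We formulate this as an a priori estimate for regular drifts (Definition \ref{def:regular}).

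\begin{theorem}[supercritical drifts]\label{thm:super}
Let $p,q\in[1,\infty]$ satisfy
\[
\frac{2s}{q}+\frac dp<2s\qquad\text{or}\qquad(p,q)=(\infty,1).
\]
Let $b$ be regular and divergence-free, let $t=\tau+r^{2s}$, and assume that
\[
r^{2s-1-\frac{2s}q-\frac dp}\,\|b\|_{L^q((\tau,t);L^p(\R^d))}\le M .
\]
Then \eqref{eq:twosided} holds with $y$ in place of $X^r_{t,\tau}(y)$, and \eqref{eq:harnack} holds for every constant curve $Y$. The constant depends only on $\{d,s,\lambda,\Lambda,p,q,M\}$. If $\frac{2s}q+\frac dp>2s$, both conclusions are false, even for $\cL_t=-(-\Delta)^s$.
\end{theorem}

The constant does not involve the Lipschitz norm of $b$. Hence the resulting bounds for solutions are inherited by all weak limits of solutions with mollified drifts. We do not claim uniqueness for rough supercritical drifts, and we leave open the borderline case $\frac{2s}q+\frac dp=2s$ with $p<\infty$. For second order equations, the analogous threshold $\frac2q+\frac dp=2$ was identified by Albritton and Dong \cite{AD23}.

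\subsection{Strategy of the proof}

The guiding idea is taken from \cite{LW24}. There, a solution is paired with a solution $\Psi$ of the dual equation that stays comparable to $(1+|x|)^{-d-2s}$. The pairing is constant in time, so the weighted mass of the solution is comparable at any two times. We prove the corresponding statement in a moving frame. At unit scale it reads
\begin{equation}\label{eq:intro-mass}
\int_{\R^d}\frac{u(t,x)}{(1+|x-Y_t|)^{d+2s}}\d x\asymp\int_{\R^d}\frac{u(\tau,x)}{(1+|x-Y_\tau|)^{d+2s}}\d x,\qquad \tau,t\in[0,1].
\end{equation}

In \cite{LW24} the bounds on $\Psi$ come from local positivity estimates and from known heat kernel upper bounds, and \eqref{eq:intro-mass} is then combined with a local Harnack inequality. These tools are not available for our drifts, so we argue in the opposite direction.

First, we remove the long jumps, as in Meyer's decomposition \cite{Mey75}. The remaining kernel decays faster than any power around the flow of the large-scale part of $b$. For this we use Davies' method \cite{Dav87} in the form of \cite{CKS87}. It was applied to nonlocal equations with drift in \cite{MM13b}, and a similar combination of truncation, interpolation and iteration is used for kinetic equations in \cite{AN26}. The drift enters only through a term $\int b\cdot\nabla\psi\,w^2$ with a smooth weight $\psi$. This term is of lower order even for many supercritical drifts.

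Second, we start the dual solution one unit of time later than needed. Its two-sided bounds on $[0,1]$ then follow from decay and conservation of mass alone. The evolution property transfers them to arbitrarily short time intervals, and this gives \eqref{eq:intro-mass}.

Third, we put the long jumps back. They act as a source which is \emph{pointwise} comparable to the weighted mass. By \eqref{eq:intro-mass}, Duhamel's formula yields the upper and the lower bound at once.

All three steps take place at a single scale. Criticality is needed only to repeat them at every scale.

\subsection{The quasi-geostrophic equation}

Consider
\begin{equation}\label{eq:SQG}
\partial_t\theta+\mathcal R^\perp\theta\cdot\nabla\theta+(-\Delta)^s\theta=0\quad\text{in }(0,\infty)\times\R^2,\qquad\theta(0)=\theta_0,
\end{equation}
where $\mathcal R^\perp=\nabla^\perp(-\Delta)^{-1/2}$. For $s>\frac12$, Jakubowski and Serafin \cite{JS20} proved that nonnegative solutions are pointwise comparable to the linear evolution. We obtain this in the critical and the supercritical range, for large data.

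\begin{corollary}\label{cor:SQG}
Let $0<s\le\frac12$, $\frac1s<p<\infty$, $t_o>0$ and $\theta_0\in L^2\cap L^p(\R^2)$. Let $\theta$ be a solution to \eqref{eq:SQG} with regular velocity, or a weak limit as $\eps\to0$ of solutions to the problems with velocity $e^{\eps\Delta}\mathcal R^\perp\theta$. Then, a.e.\ in $\{t\ge t_o\}$,
\[
|\theta(t)|\le c\,e^{-t(-\Delta)^s}|\theta_0|,\qquad\text{and}\qquad\theta(t)\ge c^{-1}e^{-t(-\Delta)^s}\theta_0\quad\text{if }\theta_0\ge0 .
\]
The constant depends only on $s$, $p$, $t_o$ and $\|\theta_0\|_p$.
\end{corollary}

\subsection{Further literature}

For $b=0$ and time-independent kernels, \eqref{eq:twosided} is due to Chen and Kumagai \cite{CK03}. A Harnack inequality without waiting time for the fractional heat equation appears in \cite{BSV17}. Recent results of this type for nonlinear equations without drift are in \cite{Pra26,CDS26}.

With a drift, two-sided bounds are known when $b$ can be treated as a perturbation of the fractional Laplacian or of a transport along a regularized flow. This covers Kato class drifts \cite{BJ07} and divergence-free drifts with a critical point singularity \cite{Jak11} for $s>\frac12$. It also covers H\"older drifts of exponent above $1-2s$ \cite{XZ14,MZ22}. A flow already appears in the bounds of \cite{MZ22}, and following the locally averaged velocity is an idea of \cite{CV10}.

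Other approaches to continuity for critical drifts are those of Constantin--Wu \cite{CW09}, Kiselev--Nazarov \cite{KN09}, who also argue by duality, and Maekawa--Miura \cite{MM13a}. Silvestre \cite{Sil12} treats drifts that need not be divergence-free.

\subsection{Outline}

Sections \ref{sec:notation} and \ref{sec:tools} contain definitions and basic tools. In Section \ref{sec:decay} we prove the decay of the truncated kernel, and in Section \ref{sec:Psi} we study the dual solution. The main results are proved in Section \ref{sec:main}. Appendix \ref{sec:app} establishes well-posedness for critical drifts.

\section{Notation and notion of weak solutions}\label{sec:notation}

We write $(\cdot,\cdot)$ for the scalar product of $L^2(\R^d)$, $\|\cdot\|_\ell$ for the norm of $L^\ell(\R^d)$, and $\|\cdot\|_{\ell\to m}$ for operator norms. We set $\delta_hF=F(\cdot+h)-F$. The notation $A\asymp B$ means $c^{-1}B\le A\le cB$. Pointwise inequalities, suprema and infima are understood up to null sets.

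The weight $\rho(z):=(1+|z|)^{-d-2s}$ satisfies
\begin{equation}\label{eq:rho}
\rho(z+h)\le(1+|h|)^{d+2s}\rho(z),\qquad \rho*\rho\le c\rho .
\end{equation}
For the second inequality, note that one of $|h|$ and $|z-h|$ is at least $|z|/2$.

We split the kernel as
\[
K=K_1+K_2,\qquad K_1:=\big(K-\tfrac\lambda2\big)\chi_{\{|x-y|\le1\}} .
\]
Then $K_1\asymp|x-y|^{-d-2s}$ for $|x-y|\le1$, and $K_2\asymp\rho(x-y)$ everywhere. Let $\cL^1_t$ be the operator with kernel $K_1$, and put
\[
J_tu(x):=\int_{\R^d}u(y)K_2(t;x,y)\d y,\qquad k_t:=J_t1 .
\]
Thus $\cL_t=\cL_t^1+J_t-k_t$, and $0\le k_t\le\bar k$ for a constant $\bar k=\bar k(d,s,\Lambda)$. We use the form
\[
\cE^{(t)}(u,v):=\frac12\iint(u(x)-u(y))(v(x)-v(y))K(t;x,y)\d x\d y,
\]
and define $\cE_1^{(t)}$ in the same way with $K_1$. Note that
\begin{equation}\label{eq:coercive}
\|w\|_{H^s}^2\asymp\cE^{(t)}_1(w,w)+\|w\|_2^2 .
\end{equation}

\begin{definition}[regular field]\label{def:regular}
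A vector field $b$ is \emph{regular} if $t\mapsto|b(t,0)|+\|\nabla b(t)\|_\infty$ is integrable on bounded time intervals.
\end{definition}

\begin{definition}[solution]\label{def:sol}
A \emph{solution} to \eqref{eq:main} on $[\tau,T]$ is a weakly continuous map $u:[\tau,T]\to L^2(\R^d)$ with $u\in L^2((\tau,T);H^s(\R^d))$ such that
\begin{equation}\label{eq:weak}
(u(t),\varphi)-(u(\tau),\varphi)=\int_\tau^t\Big[\langle b,u\nabla\varphi\rangle-\cE^{(t')}(u,\varphi)\Big]\d t'
\end{equation}
for all $t\in[\tau,T]$ and $\varphi\in C_c^\infty(\R^d)$.
\end{definition}

For regular $b$ the bracket is the integral $\int b\cdot u\nabla\varphi\d x$. For critical $b$ it is $\lim_{\eps\to0}\int b_\eps\cdot u\nabla\varphi\d x$, which exists by Lemma \ref{lem:besov}. For $b\in\BMO$ this limit is again the usual integral.

\begin{remark}[scaling]\label{rem:scaling}
If $u$ solves \eqref{eq:main}, then $u(\tau+r^{2s}t,rx)$ solves an equation of the same form. Its kernel satisfies \eqref{eq:K}, and its drift is $r^{2s-1}b(\tau+r^{2s}t,rx)$. This transformation preserves \eqref{eq:crit} and takes $b_r$ to the field $b_1$ of the new drift. It multiplies the norm in $L^q_tL^p_x$ by $r^{2s-1-2s/q-d/p}$.
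\end{remark}

\section{Collecting tools}\label{sec:tools}

\subsection{Equations with regular drift}

For regular $b$, we denote by $P_{t,\tau}$ the solution operators of \eqref{eq:main}. We denote by $Q_{t,\tau}$ those of the same equation with $\cL^1_t$ in place of $\cL_t$.

\begin{lemma}\label{lem:regular}
Let $b$ be regular and divergence-free, and let $U\in\{P,Q\}$.
\begin{enumerate}
\item[(i)] The Cauchy problem is well posed in $L^2$. Solutions are continuous in $L^2$ and satisfy the energy identity and Duhamel's formula. We have $U_{t,t'}U_{t',\tau}=U_{t,\tau}$. The adjoints $U^*_{t,\tau}$ are the solution operators of the dual equation, which after time reversal has the same form with drift $-b$.
\item[(ii)] $U_{t,\tau}$ and $U_{t,\tau}^*$ preserve positivity and integrals, and are contractions on every $L^\ell$.
\item[(iii)] Let $\psi(t,x)=\psi_0(x-Y_t)$, where $Y$ is absolutely continuous, $\psi_0\in C^1$, and $|\psi_0|+(1+|z|)|\nabla\psi_0|$ is bounded. If $u(t)=Q_{t,\tau}f$ with $0\le f\in L^2\cap L^\infty$, and $\ell\ge2$, then
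\[
\frac{\d}{\d t}\int e^{\ell\psi}u^\ell\d x=-\ell\,\cE_1^{(t)}\big(u,e^{\ell\psi}u^{\ell-1}\big)+\ell\int(\partial_t\psi+b\cdot\nabla\psi)e^{\ell\psi}u^\ell\d x .
\]
\item[(iv)] For $0<t-\tau\le3$ we have $\|Q_{t,\tau}\|_{1\to\infty}\le c(d,s,\lambda)(t-\tau)^{-d/2s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The flow $\Phi_t$ of $b$ is bi-Lipschitz and preserves Lebesgue measure. The function $\tilde u(t,y)=u(t,\Phi_t(y))$ solves the equation without drift whose kernel is $K(t;\Phi_t(y),\Phi_t(y'))$, respectively $K_1(t;\Phi_t(y),\Phi_t(y'))$. The corresponding forms are symmetric, bounded on $H^s$, and coercive up to a multiple of $\|\cdot\|_2^2$. Their constants depend on $\Phi$, which is harmless for qualitative statements.

Hence (i) follows from Lions' theory for $H^s\subset L^2\subset H^{-s}$ \cite{LM72}, and (iii) is the usual chain rule in that setting, written in the original variables. Testing with $\tilde u_-$ and with $(\tilde u-\|f\|_\infty)_+$ gives positivity and the contraction in $L^\infty$. Duality and interpolation give the other exponents.

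We next show that $Q$ preserves integrals. By density we may take $f$ bounded with compact support. The transformed kernel $\tilde K_1$ has bounded range. Testing with $\omega^2\tilde u$, where $\omega=\min\{1+|y|,n\}^d$, using Gronwall's lemma and letting $n\to\infty$, we obtain
\[
\int_\tau^t\iint(1+|y|)^{2d}|\tilde u(y)-\tilde u(y')|^2\tilde K_1\d y\d y'\d t'<\infty .
\]
By the Cauchy--Schwarz inequality, $|\tilde u(y)-\tilde u(y')|\,|y-y'|\,\tilde K_1$ is integrable. Testing with a cutoff function for $B_R$ therefore produces an error $O(R^{-1})$, and $\int\tilde u\d y$ is constant. The claim for $P$ follows from Duhamel's formula, since $J_t-k_t$ is bounded on $L^1$ and $\int(J_t-k_t)u\d x=0$. The adjoints are covered by (i).

Finally, (iv) is Nash's argument \cite{Nas58}. The identity $\frac{\d}{\d t}\|u\|_2^2=-2\cE_1^{(t)}(u,u)$ does not involve $b$. Together with \eqref{eq:coercive}, the contraction in $L^1$, and the inequality $\|u\|_2^{2+4s/d}\le c\|u\|_{H^s}^2\|u\|_1^{4s/d}$, it gives $\|Q_{t,\tau}\|_{1\to2}\le c(t-\tau)^{-d/4s}$. The same holds for $Q^*$, and (iv) follows by composition.
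\end{proof}

We denote the kernel of $Q_{t,\tau}$ by $G(t,x;\tau,y)$. By (ii), it is nonnegative and has integral one in $x$ and in $y$.

\subsection{An algebraic estimate}

The following inequality is a version of one in \cite{CKS87}.

\begin{lemma}\label{lem:algebra}
Let $A,B\ge0$, $\ell\ge2$ and $|\beta|\le a$. Then
\[
A^\ell+B^\ell-e^\beta A^{\ell-1}B-e^{-\beta}AB^{\ell-1}\ge\frac1\ell\big(A^{\ell/2}-B^{\ell/2}\big)^2-c(a)\,\ell\beta^2(A^\ell+B^\ell).
\]
\end{lemma}

\begin{proof}
By symmetry we may assume $A\ge B$. With $Z=A^{\ell-1}-B^{\ell-1}$, the left-hand side equals
\[
(A-B)Z-(\cosh\beta-1)(A^{\ell-1}B+AB^{\ell-1})-\sinh\beta\,(A^{\ell-1}B-AB^{\ell-1}).
\]
We have $0\le A^{\ell-1}B-AB^{\ell-1}\le AZ$ and $Z\le(\ell-1)A^{\ell-2}(A-B)$. Therefore
\[
|\sinh\beta|\,AZ\le\tfrac12(A-B)Z+\tfrac{\ell-1}2\sinh^2\beta\,A^\ell .
\]
It remains to use $(A-B)Z\ge\frac{4(\ell-1)}{\ell^2}(A^{\ell/2}-B^{\ell/2})^2$, which follows from the Cauchy--Schwarz inequality for $\int_B^A\xi^{\ell/2-1}\d\xi$.
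\end{proof}

\subsection{An estimate for critical drifts}

With $q$ and $\gamma$ as in \eqref{eq:crit}, we set
\begin{equation}\label{eq:sigma}
\sigma:=s\Big(1-\frac1q\Big)\in(0,s],\qquad\text{so that}\qquad\gamma=1-2\sigma .
\end{equation}
For $F\in L^1$ we write $|F|_\sigma:=\sup_{h\ne0}|h|^{-\sigma}\|\delta_hF\|_1$. Since $\|\delta_hv\|_2\le c|h|^\sigma\|v\|_{H^\sigma}$, we have
\begin{equation}\label{eq:product}
|vw|_\sigma\le c\big(\|v\|_{H^\sigma}\|w\|_2+\|v\|_2\|w\|_{H^\sigma}\big).
\end{equation}

\begin{lemma}\label{lem:besov}
Let $[b]_\gamma<\infty$ and $0<\eps\le r$. Then $\|b_\eps-b_r\|_\infty\le c(\eps,r)[b]_\gamma$, and for all $F\in L^1(\R^d;\R^d)$
\[
\Big|\int(b_\eps-b_r)\cdot F\d x\Big|\le c(d,\sigma)\,r^{1-\sigma}[b]_\gamma|F|_\sigma .
\]
If $|F|_\sigma<\infty$, the integral has a limit $\langle b-b_r,F\rangle$ as $\eps\to0$, which obeys the same bound.
\end{lemma}

\begin{proof}
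We have $b_\eps-b_r=-\int_{\eps^2}^{r^2}\dv\big(e^{\xi\Delta/2}\nabla e^{\xi\Delta/2}b\big)\d\xi$, which gives the first claim. The gradient of the Gaussian has mean zero, so $\|\nabla e^{\xi\Delta/2}F\|_1\le c\,\xi^{(\sigma-1)/2}|F|_\sigma$. Hence the integral is bounded by
\[
c\,[b]_\gamma|F|_\sigma\int_0^{r^2}\xi^{\frac{\gamma+\sigma}2-1}\d\xi,
\]
and $\gamma+\sigma=1-\sigma>0$. Applied with small $r$, this bound also gives the Cauchy property.
\end{proof}

In particular, if $b$ is a critical drift, then $b_r$ is regular and divergence-free for every $r>0$.

\section{Decay of the truncated kernel}\label{sec:decay}

Up to the end of Subsection \ref{subsec:pointwise} we work at unit scale, under a hypothesis that covers both critical and supercritical drifts.

\begin{assumption}
The drift $b$ is regular and divergence-free on $(0,1)$. There are a regular field $\bar b$, a function $m\ge0$, and numbers $q\in[1,\infty]$, $\vartheta\in[0,1)$, $M\ge0$, with $\vartheta=0$ or $\frac1q+\vartheta<1$, such that
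\[
\int_0^1\|\nabla\bar b(t)\|_\infty\d t+\|m\|_{L^q(0,1)}\le M
\]
and, for a.e.\ $t\in(0,1)$,
\begin{equation}\label{eq:form}
\Big|\int(b-\bar b)(t)\cdot\Theta\,w^2\d x\Big|\le m(t)\,\|w\|_2^{2-2\vartheta}\|w\|_{H^s}^{2\vartheta}
\end{equation}
for all compactly supported $w\in H^s$ and all vector fields $\Theta$ with $|\Theta|\le1$, $|\nabla\Theta|\le1$.
\end{assumption}

Constants now depend only on $\{d,s,\lambda,\Lambda,q,\vartheta,M\}$, unless we say otherwise. We extend $b$, $\bar b$ and $m$ by zero outside $(0,1)$. Assumption (H) is preserved by time reversal, so every statement about $Q$ has a counterpart for $Q^*$.

Let $X_{t,\tau}$ be the flow of $\bar b$. We call the integral curves of $\bar b$ \emph{trajectories}. By Gronwall's lemma, $X_{t,\tau}$ and its inverse have Lipschitz constant at most $e^M$. Hence
\begin{equation}\label{eq:flow}
\rho(Y_t-Y'_t)\asymp\rho(Y_\tau-Y'_\tau)\qquad\text{for all trajectories }Y,Y'\text{ and all }t,\tau .
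\end{equation}

\begin{proposition}\label{prop:decay}
Assume (H). For every $a>0$ there is $c_a$ such that, for $-1\le\tau<t\le2$,
\[
G(t,x;\tau,y)\le c_a(t-\tau)^{-d/2s}\big(1+|x-X_{t,\tau}(y)|\big)^{-a}.
\]
\end{proposition}

\begin{proof}
Let $Y$ be a trajectory and put $\psi(t,x)=\psi_0(x-Y_t)$, where $\psi_0\in C^2$ is bounded and
\begin{equation}\label{eq:admissible}
(1+|z|)|\nabla\psi_0(z)|+|\nabla^2\psi_0(z)|\le a_0 .
\end{equation}
In this proof, constants may depend on $a_0$, but not on $\|\psi_0\|_\infty$. We set $Q^\psi_{t,\tau}:=e^{\psi(t)}Q_{t,\tau}e^{-\psi(\tau)}$.

\emph{Step 1: a weighted $L^\ell$ estimate.} Let $\ell\ge2$, let $u$ be as in Lemma \ref{lem:regular}(iii), and put $w=(e^\psi u)^{\ell/2}$. We apply Lemma \ref{lem:algebra} with $A=(e^\psi u)(x)$, $B=(e^\psi u)(y)$ and $\beta=\psi(x)-\psi(y)$. Since $\int|x-y|^2K_1\d y\le c$, it gives
\[
\ell\,\cE_1^{(t)}\big(u,e^{\ell\psi}u^{\ell-1}\big)\ge\cE_1^{(t)}(w,w)-c\ell^2\|w\|_2^2 .
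\]
Moreover,
\[
\partial_t\psi+b\cdot\nabla\psi=\big(\bar b(t,x)-\bar b(t,Y_t)\big)\cdot\nabla\psi+(b-\bar b)\cdot\nabla\psi .
\]
By \eqref{eq:admissible}, the first term is at most $a_0m_0(t)$, where $m_0(t):=\|\nabla\bar b(t)\|_\infty$. For the second we use \eqref{eq:form} with $\Theta=\nabla\psi/a_0$. This is allowed for all $w\in H^s$ by a cutoff argument, because $(b-\bar b)\cdot\nabla\psi$ is bounded for a.e.\ $t$. Put $\kappa=\vartheta/(1-\vartheta)$. By Young's inequality and \eqref{eq:coercive},
\[
a_0\ell m\,\|w\|_2^{2-2\vartheta}\|w\|_{H^s}^{2\vartheta}\le\cE_1^{(t)}(w,w)+c\big(1+(\ell m)^{1+\kappa}\big)\|w\|_2^2 .
\]
We insert these bounds in Lemma \ref{lem:regular}(iii) and recall that $\|w\|_2^2=\|e^\psi u\|_\ell^\ell$. Gronwall's lemma gives
\begin{equation}\label{eq:Lell}
\|Q^\psi_{t,\tau}\|_{\ell\to\ell}\le\exp\Big(c\int_\tau^t\big(\ell+m_0+\ell^\kappa m^{1+\kappa}\big)\d t'\Big).
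\end{equation}

\emph{Step 2: iteration.} For $f\ge0$, the Cauchy--Schwarz inequality with respect to the kernel $G$ gives $(Q^\psi f)^2\le(Q^{2\psi}f)(Qf)$. By Lemma \ref{lem:regular}(ii), (iv), we have $\|Q_{t,\tau}\|_{\ell\to\infty}\le(c(t-\tau)^{-d/2s})^{1/\ell}$. Hence
\begin{equation}\label{eq:doubling}
\|Q^\psi_{t,\tau}\|_{\ell\to2\ell}\le\|Q^{2\psi}_{t,\tau}\|_{\ell\to\ell}^{1/2}\big(c(t-\tau)^{-d/2s}\big)^{1/(2\ell)} .
\end{equation}
Divide $[\tau,t)$ into consecutive intervals $I_j$ of length $(N-1)N^{-j}(t-\tau)$, $j\ge1$. We claim that, for a suitable $N=N(q,\vartheta)\ge4$,
\[
\sum_{j\ge1}\int_{I_j}\big(2^j+m_0+2^{j\kappa}m^{1+\kappa}\big)\d t'\le c .
\]
If $\vartheta=0$, then $\kappa=0$ and this is clear. Otherwise $1+\kappa<q$, and
\[
\int_{I_j}m^{1+\kappa}\d t'\le M^{1+\kappa}|I_j|^{1-(1+\kappa)/q}.
\]
So the sum converges if $N$ is large.

We apply \eqref{eq:doubling} on $I_j$ with $\ell=2^j$, and use \eqref{eq:Lell} for $2\psi$. Note that $\sum_{j\ge1}2^{-j-1}=\frac12$ and $\sum_j j2^{-j}<\infty$. At the right endpoint $t_j$ of $I_j$ we obtain
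\[
\|Q^\psi_{t_j,\tau}f\|_{2^{j+1}}\le c(t-\tau)^{-d/4s}\|f\|_2 ,
\]
with $c$ independent of $j$. Since $Q^\psi_{t_j,\tau}f\to Q^\psi_{t,\tau}f$ in $L^2$, it follows that $\|Q^\psi_{t,\tau}\|_{2\to\infty}\le c(t-\tau)^{-d/4s}$.

The same argument for the dual equation and the weight $-\psi$ bounds $\|Q^\psi_{t,\tau}\|_{1\to2}$. Composing the two bounds on the two halves of $[\tau,t]$, we arrive at
\[
G(t,x;\tau,y)\le c(t-\tau)^{-d/2s}\exp\big(\psi_0(y-Y_\tau)-\psi_0(x-Y_t)\big).
\]

\emph{Step 3: choice of the weight.} The functions
\[
\psi_0(z)=\frac a2\log\frac{1+|z|^2}{1+|z|^2/n^2},\qquad n\ge1,
\]
satisfy \eqref{eq:admissible} with $a_0=c(d)a$. Outside a single null set, the last bound holds for all $n\in\mathbb N$ and all trajectories with $Y_\tau\in\mathbb Q^d$. We let $n\to\infty$ and then $Y_\tau\to y$.
\end{proof}

\section{The dual solution and its properties}\label{sec:Psi}

Fix a trajectory $Y$ and write $\phi(t,x):=\rho(x-Y_t)$. The constants below do not depend on $Y$. As in \cite{LW24}, we solve the dual equation with this weight as final datum. We prescribe it at time $2$, although we only need the solution on $[0,1]$.

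\begin{lemma}\label{lem:Psi}
Assume (H), and let $\Psi(t):=Q^*_{2,t}\phi(2)$. Then $\Psi\asymp\phi$ in $[0,1]\times\R^d$.
\end{lemma}

\begin{proof}
Let $t\in[0,1]$ and $z=X_{2,t}(y)$. By \eqref{eq:flow}, $\rho(z-Y_2)\asymp\phi(t,y)$. By \eqref{eq:rho},
\[
\int G(2,x;t,y)\rho(x-z)\d x\le\frac{\Psi(t,y)}{\rho(z-Y_2)}\le\int\frac{G(2,x;t,y)}{\rho(x-z)}\d x .
\]
Since $2-t\ge1$, Proposition \ref{prop:decay} gives $G(2,x;t,y)\le c(1+|x-z|)^{-2d-2s-1}$. So the right-hand side is bounded. The same bound and $\int G\d x=1$ show that $\int_{B_R(z)}G\d x\ge\frac12$ for some $R$ depending only on the data. So the left-hand side is bounded below.
\end{proof}

Proposition \ref{prop:decay} degenerates as $t-\tau\to0$. The next estimate does not.

\begin{lemma}\label{lem:weights}
Assume (H). For all $0\le\tau<t\le1$,
\[
Q^*_{t,\tau}\phi(t)\asymp\phi(\tau),\qquad Q_{t,\tau}\phi(\tau)\asymp\phi(t).
\]
\end{lemma}

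\begin{proof}
By positivity and Lemma \ref{lem:Psi},
\[
Q^*_{t,\tau}\phi(t)\asymp Q^*_{t,\tau}\Psi(t)=\Psi(\tau)\asymp\phi(\tau).
\]
The second statement is the time reversal of the first. It uses $Q_{t,-1}\phi(-1)$ in place of $\Psi(t)$.
\end{proof}

\section{Two-sided bounds and Harnack estimates}\label{sec:main}

\subsection{Time-insensitive weighted $L^1$ estimate}

Assume (H), and let $u(t)=P_{t,\tau}f$ with $0\le f\in L^2$ and $0\le\tau<t\le1$. We apply Duhamel's formula for $Q$ twice. For $u$ the source is $(J-k)u\le Ju$. For $\tilde u=e^{\bar k(t-\tau)}u$ the source is $(J+\bar k-k)\tilde u\ge Ju$. It follows that
\begin{equation}\label{eq:duhamel}
u(t)\asymp Q_{t,\tau}f+\int_\tau^tQ_{t,t'}J_{t'}u(t')\d t' .
\end{equation}

\begin{proposition}\label{prop:mass}
Assume (H), and let $u$ be as above. For every trajectory $Y$,
\[
\int u(t,x)\rho(x-Y_t)\d x\asymp\int f(x)\rho(x-Y_\tau)\d x .
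\]
\end{proposition}

\begin{proof}
Let $\mu(t)=(u(t),\phi(t))$, which is bounded because $\rho\in L^2$. We pair \eqref{eq:duhamel} with $\phi(t)$ and use Lemma \ref{lem:weights}. Since $J_{t'}$ is symmetric, we get
\[
\mu(t)\asymp\mu(\tau)+\int_\tau^t\big(u(t'),J_{t'}\phi(t')\big)\d t' .
\]
The integral is nonnegative, which gives the lower bound. By \eqref{eq:rho}, $J_{t'}\phi(t')\le c\phi(t')$, so the upper bound follows from Gronwall's lemma.
\end{proof}

\subsection{Pointwise estimates at unit scale}\label{subsec:pointwise}

\begin{proposition}\label{prop:unit}
Assume (H). For $0\le\tau<t\le1$, the operator $P_{t,\tau}$ has a kernel $\Gamma$ with
\begin{equation}\label{eq:unit}
c^{-1}(t-\tau)\le\frac{\Gamma(t,x;\tau,y)}{\rho(x-X_{t,\tau}(y))}\le c\,(t-\tau)^{-d/2s}.
\end{equation}
Moreover, if $u\ge0$ is a solution on $[0,1]$ and $Y$ is a trajectory, then
\begin{equation}\label{eq:unit-harnack}
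u(t,x)\asymp\int u(t_3,y)\rho(y-Y_{t_3})\d y\qquad\text{for }t\in[\tfrac14,1],\ x\in B_1(Y_t),\ t_3\in[0,1].
\end{equation}
\end{proposition}

\begin{proof}
Let $u$ be as in \eqref{eq:duhamel}, and set $F(x):=\int f(y)\rho(x-X_{t,\tau}(y))\d y$. We first use $K_2\asymp\rho$ and Tonelli's theorem. Then we apply Lemma \ref{lem:weights} to the trajectory through $y$ at time $t'$. This gives
\begin{align*}
Q_{t,t'}J_{t'}u(t')(x)&\asymp\int u(t',y)\,\big[Q_{t,t'}\rho(\cdot-y)\big](x)\d y\\
&\asymp\int u(t',y)\,\rho\big(x-X_{t,t'}(y)\big)\d y .
\end{align*}
Let $Y'$ be the trajectory with $Y'_t=x$. By \eqref{eq:flow} and Proposition \ref{prop:mass}, the last integral is comparable to
\[
\int u(t',y)\rho(y-Y'_{t'})\d y\asymp\int f(y)\rho(y-Y'_\tau)\d y\asymp F(x).
\]
Thus the integral in \eqref{eq:duhamel} is comparable to $(t-\tau)F(x)$. By Proposition \ref{prop:decay}, $0\le Q_{t,\tau}f\le c(t-\tau)^{-d/2s}F$. Hence
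\[
c^{-1}(t-\tau)F\le P_{t,\tau}f\le c(t-\tau)^{-d/2s}F .
\]
Since $f\ge0$ is arbitrary, the kernel exists and satisfies \eqref{eq:unit}.

Now let $t\ge\frac14$ and $x\in B_1(Y_t)$. By \eqref{eq:rho} and \eqref{eq:flow}, $\rho(x-X_{t,0}(y))\asymp\rho(y-Y_0)$. So \eqref{eq:unit} gives \eqref{eq:unit-harnack} for $t_3=0$. The other values of $t_3$ follow from Proposition \ref{prop:mass}.
\end{proof}

\subsection{Proof of Theorems \ref{thm:kernel} and \ref{thm:harnack}}

Existence and uniqueness are proved in Proposition \ref{prop:wp}. That proposition also shows that the solution operators $P^\eps_{t,\tau}$ for the drift $b_\eps$ converge, in the weak operator topology of $L^2$, to the solution operators $P_{t,\tau}$ for $b$. By Remark \ref{rem:scaling} we may assume that $r=1$ and that the time interval is $[0,1]$.

We check that, for $0<\eps\le1$, the drift $b_\eps$ satisfies (H) with $\bar b=b_1$ and with constants independent of $\eps$. First, $\int_0^1\|\nabla b_1\|_\infty\d t\le M$. Second, let $\Theta$ and $w$ be as in \eqref{eq:form}. By \eqref{eq:product} and interpolation,
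\[
|\Theta w^2|_\sigma\le c\|w\|_2\|w\|_{H^\sigma}\le c\|w\|_2^{2-\sigma/s}\|w\|_{H^s}^{\sigma/s}.
\]
Lemma \ref{lem:besov} therefore gives \eqref{eq:form} with
\[
m(t)=c\,[b(t)]_\gamma,\qquad\vartheta=\frac{\sigma}{2s}=\frac12\Big(1-\frac1q\Big).
\]
Since $q>1$, we have $\frac1q+\vartheta<1$.

Thus Propositions \ref{prop:mass} and \ref{prop:unit} apply to $P^\eps$, with the flow $X^1$ of $b_1$. Their conclusions are linear inequalities for $P^\eps_{t,\tau}f$, $f\ge0$, and so they pass to the weak limit. In particular, $P_{t,\tau}$ has a kernel $\Gamma$ with
\begin{equation}\label{eq:limit}
\Gamma(t,x;\tau,y)\asymp\rho\big(x-X^1_{t,\tau}(y)\big)\qquad\text{for }0\le\tau<t\le1,\quad t-\tau\ge\tfrac14 .
\end{equation}
For $(\tau,t)=(0,1)$ this is \eqref{eq:twosided}. Likewise, \eqref{eq:unit-harnack} is \eqref{eq:harnack}. \qed

\medskip

We record that $P^*_{t,\tau}$ preserves integrals. Indeed, let $g\in L^2$ have compact support. By \eqref{eq:unit}, the functions $P^{\eps*}_{t,\tau}g$ are dominated by a multiple of $\rho$, uniformly in $\eps$. So their integrals converge.

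\subsection{Proof of Theorem \ref{thm:holder}}

We deduce continuity from the two-sided bounds, in the spirit of Nash \cite{Nas58}. Let $0<\varrho\le r$, and let $g_1,g_2\in L^2$ be nonnegative functions with integral one that are supported in a ball $B_\varrho(x_o)$. Put $\Psi_i(t')=P^*_{t,t'}g_i$ and $\tau_j=t-2^j\varrho^{2s}$. We claim that, as long as $\tau_j\ge\tau$,
\begin{equation}\label{eq:contraction}
|\Psi_1(\tau_j)-\Psi_2(\tau_j)|\le A_j\Psi_1(\tau_j),\qquad A_j=A_0(1-\delta)^j,
\end{equation}
where $A_0$ and $\delta\in(0,1)$ depend only on the data.

For $j=0$ this follows from \eqref{eq:twosided}, which gives $\Psi_1(\tau_0)\asymp\Psi_2(\tau_0)$. Assume that \eqref{eq:contraction} holds for some $j$, and that $\tau_{j+1}\ge\tau$. We rescale so that $\tau_{j+1}=0$, $\tau_j=\frac12$ and $t=1$; then $\varrho\le1$. Let $Z$ be the integral curve of the rescaled field $b_1$ with $Z_1=x_o$. By \eqref{eq:limit},
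\[
\Psi_1(t')\asymp\rho(\cdot-Z_{t'})\qquad\text{for }t'\in\{0,\tfrac12\}.
\]
The dual solutions $v_\pm:=A_j\Psi_1\pm(\Psi_1-\Psi_2)$ satisfy
\[
0\le v_\pm(\tfrac12)\le2A_j\Psi_1(\tfrac12),\qquad\int v_\pm(\tfrac12,z)\d z=A_j .
\]
Hence $v_\pm(\frac12)$ has mass at least $A_j/2$ in $B_R(Z_{1/2})$, for some $R$ depending only on the data. By \eqref{eq:limit}, \eqref{eq:rho} and \eqref{eq:flow},
\[
v_\pm(0,y)=\int\Gamma(\tfrac12,z;0,y)\,v_\pm(\tfrac12,z)\d z\ge c^{-1}A_j\,\rho(y-Z_0)\ge\delta A_j\Psi_1(0,y).
\]
This is \eqref{eq:contraction} for $j+1$.

By positivity, \eqref{eq:contraction} persists at all earlier times. Taking the largest admissible $j$, we obtain $|\Psi_1(\tau)-\Psi_2(\tau)|\le c(\varrho/r)^\alpha\Psi_1(\tau)$ for some $\alpha\in(0,1)$. Therefore
\[
|(u(t),g_1-g_2)|=|(u(\tau),\Psi_1(\tau)-\Psi_2(\tau))|\le c(\varrho/r)^\alpha\big(|u(\tau)|,\Psi_1(\tau)\big).
\]
Let $x,x'\in B_r(Y_t)$ be Lebesgue points of $u(t)$ with $|x-x'|\le r$. We take $\varrho=|x-x'|$, let $x_o$ be their midpoint, and let $g_1$ and $g_2$ concentrate at $x$ and $x'$. Bounding $\Psi_1(\tau)$ by \eqref{eq:twosided} gives the claim. If $|x-x'|>r$, the claim follows directly from \eqref{eq:twosided}. The last assertion of the theorem follows from the Cauchy--Schwarz inequality. \qed

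\subsection{Proof of the estimates in Theorem \ref{thm:super} and of Corollary \ref{cor:SQG}}

By Remark \ref{rem:scaling} we may assume that $[\tau,t]=[0,1]$. Put $\vartheta=d/(2sp)$. Then $\vartheta=0$ or $\frac1q+\vartheta<1$. The H\"older and Gagliardo--Nirenberg inequalities give
\[
\int|b|\,w^2\d x\le\|b\|_p\|w\|_{2p'}^2\le c\|b\|_p\|w\|_2^{2-2\vartheta}\|w\|_{H^s}^{2\vartheta}.
\]
So (H) holds with $\bar b=0$, and Proposition \ref{prop:unit} yields the estimates in Theorem \ref{thm:super}. Their failure for $\frac{2s}q+\frac dp>2s$ is shown in Example \ref{ex:sharp}.

For the corollary, first let $b=\mathcal R^\perp\theta$ be regular. By Lemma \ref{lem:regular}(ii) and the boundedness of the Riesz transforms, $\|b(t)\|_p\le c\|\theta_0\|_p$. We apply Theorem \ref{thm:super} with $q=\infty$ and $\tau=0$, which is allowed since $\frac2p<2s$. The exponent $2s-1-\frac2p$ is negative, so the same $M$ works for all $t\ge t_o$. Hence $\Gamma(t,\cdot\,;0,\cdot)$ is comparable to the fractional heat kernel, and the two bounds follow.

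The same argument applies to the regular velocity $e^{\eps\Delta}\mathcal R^\perp\theta$, uniformly in $\eps$. Both bounds pass to weak limits. \qed

\subsection{The estimates fail beyond the threshold}

As in \cite{AD23}, we let the drift carry a small ball over a long distance before diffusion can act on it.

\begin{example}\label{ex:sharp}
Let $\frac{2s}q+\frac dp>2s$ and $\cL_t=-(-\Delta)^s$. Fix a unit vector $e$ and $L\ge2$. Let $u^0(t,x)=H(1+t,x-Le)$, where $H$ is the fractional heat kernel. On $[0,1]\times\R^d$ we have $u^0\asymp\rho(\cdot-Le)$ and $|\nabla u^0|\le c$.

Since $d\ge2$, there is a divergence-free field $V\in C_c^\infty(B_2;\R^d)$ with $V=-e$ in $B_1$. For small $\eps,\varrho>0$, put $\delta=\eps\varrho^{2s}$ and $t_o=\frac12-\delta$, and define
\[
Y_t=\frac{\frac12-t}{\delta}\,Le,\qquad b(t,x)=\frac L\delta\,V\Big(\frac{x-Y_t}{\varrho}\Big)\chi_{(t_o,\frac12)}(t).
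\]
This drift is regular and divergence-free, and
\[
\|b\|_{L^q_tL^p_x}=cL\,\eps^{\frac1q-1}\varrho^{\frac{2s}q+\frac dp-2s},\qquad\|b\|_{L^1_tL^1_x}=cL\varrho^d .
\]
Let $u$ be the solution with $u(0)=u^0(0)$. Then $u(t_o)=u^0(t_o)\ge c_o$ in $B_1(Le)$, where $c_o=c_o(d,s)>0$.

Take $\zeta_0\in C_c^\infty(B_1)$ with $0\le\zeta_0\le1$ and $\zeta_0=1$ in $B_{1/2}$, and put $\zeta(t,x)=\zeta_0((x-Y_t)/\varrho)$. On $(t_o,\frac12)$ we have $\partial_t\zeta+b\cdot\nabla\zeta=0$ and $|(-\Delta)^s\zeta|\le c\varrho^{-2s}$. Duhamel's formula gives $P_{1/2,t_o}\zeta(t_o)\ge\zeta(\frac12)-c\eps$. We fix $\eps$ so that $c\eps\le\frac12$. Then
\[
u(\tfrac12,\cdot)\ge c_o/2\qquad\text{in }B_{\varrho/2}.
\]
On the other hand, $u^0$ solves the equation with source $b\cdot\nabla u^0$. Duhamel's formula gives $\|u(t)-u^0(t)\|_1\le cL\varrho^d$, and therefore
\[
\inf_{B_1}u(t,\cdot)\le cL^{-d-2s}+cL\varrho^d\qquad\text{for all }t\in[0,1].
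\]
For $\varrho$ small in terms of $L$, we conclude that $\|b\|_{L^q_tL^p_x}\le1$ and
\[
\sup_{B_1}u(\tfrac12,\cdot)\ge c^{-1}L^{d+2s}\inf_{B_1}u(t,\cdot)\qquad\text{for all }t\in[0,1].
\]
Since $L$ is arbitrary, the Harnack inequality fails, with or without a waiting time. The two-sided bound fails as well, because it would imply the Harnack inequality at $t=\frac12$. This completes the proof of Theorem \ref{thm:super}.
\end{example}

\appendix

\section{Well-posedness for critical drifts}\label{sec:app}

The uniqueness proof below is a commutator argument of the kind introduced in \cite{DL89,CET94}.

\begin{proposition}\label{prop:wp}
Let $b$ be a critical drift, $\tau\in[0,T)$ and $f\in L^2(\R^d)$. There is a unique solution $u$ on $[\tau,T]$ with $u(\tau)=f$. If $u^\eps$ is the solution for the drift $b_\eps$ with the same datum, then $u^\eps(t)\rightharpoonup u(t)$ in $L^2$ for every $t\in[\tau,T]$.
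\end{proposition}

Let $\sigma$ be as in \eqref{eq:sigma}, so that $\sigma/s=1/q'$. By interpolation, $L^\infty_tL^2_x\cap L^2_tH^s_x$ embeds into $L^{2q'}_tH^\sigma_x$. Hence every solution satisfies
\begin{equation}\label{eq:integrable}
\int_\tau^T[b(t)]_\gamma\big(1+\|u(t)\|_{H^\sigma}^2\big)\d t<\infty .
\end{equation}

\subsection{Existence}

By the energy identity, $u^\eps$ is bounded in $L^\infty_tL^2_x\cap L^2_tH^s_x$. Along a subsequence it converges to some $u$, weakly-$*$ in this space and weakly in $L^{2q'}_tH^\sigma_x$. In \eqref{eq:weak} we write
\[
\langle b_\eps,u^\eps\nabla\varphi\rangle=\langle b_1,u^\eps\nabla\varphi\rangle+\langle b-b_1,u^\eps\nabla\varphi\rangle-\langle b-b_\eps,u^\eps\nabla\varphi\rangle .
\]
After integration in time, the first term converges because $b_1\in L^1_tL^\infty_{\mathrm{loc}}$. By Lemma \ref{lem:besov} and \eqref{eq:product}, the second is a bounded linear functional of $u^\eps\in L^{2q'}_tH^\sigma_x$, and the third is $O(\eps^{1-\sigma})$.

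So the right-hand side of \eqref{eq:weak} converges for every $t$, and its limit is continuous in $t$. It follows that $u$ has a weakly continuous representative which is a solution, and that $u^\eps(t)\rightharpoonup u(t)$ for every $t$. Convergence of the whole family follows from uniqueness.

\subsection{Uniqueness}

Let $u$ be a solution with $u(\tau)=0$. Let $S$ be the convolution with a standard even mollifier $\eta_\eps$ supported in $B_\eps$. Testing with $S\varphi$ shows that
\[
\partial_tSu+b_\eps\cdot\nabla Su=g,
\]
where
\begin{gather*}
(g,\varphi)=(Ru,\varphi)+\langle b-b_\eps,u\nabla S\varphi\rangle-\cE^{(t)}(u,S\varphi),\\
Ru(x)=\int\big(b_\eps(x)-b_\eps(y)\big)\cdot\nabla\eta_\eps(x-y)\,u(y)\d y .
\end{gather*}
For fixed $\eps$ we have $g\in L^1_tL^2_x$, by Lemma \ref{lem:besov}, \eqref{eq:product} and \eqref{eq:integrable}. Since $b_\eps$ is regular and divergence-free, integration along its flow gives
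\begin{equation}\label{eq:mollified}
\tfrac12\|Su(t)\|_2^2+\int_\tau^t\cE^{(t')}(u,S^2u)\d t'=\int_\tau^t(\mathbf I_\eps+\mathbf{II}_\eps)\d t',
\end{equation}
with $\mathbf I_\eps=(Ru,Su)$ and $\mathbf{II}_\eps=\langle b-b_\eps,u\nabla S^2u\rangle$. At a fixed time, put
\[
\omega_\eps:=\sup_{0<|h|\le2\eps}|h|^{-\sigma}\|\delta_hu\|_2 .
\]
We have $\omega_\eps\le c\|u\|_{H^\sigma}$. Moreover, $\omega_\eps\to0$ as $\eps\to0$, because smooth functions are dense in $H^\sigma$ and $\sigma<1$.

To estimate $\mathbf I_\eps$, let
\[
N(x,y)=\big(b_\eps(x)-b_\eps(y)\big)\cdot\nabla(\eta_\eps*\eta_\eps)(x-y).
\]
This kernel is symmetric, and $\int N(x,y)\d y=0$ because $\dv b_\eps=0$. For compactly supported $u$, we have $(b_\eps\cdot\nabla Su,Su)=0$, and hence
\[
\mathbf I_\eps=\int u\,b_\eps\cdot\nabla S^2u\d x=-\frac14\iint(u(x)-u(y))^2N(x,y)\d x\d y .
\]
The first and the last expression are continuous on $L^2$, so they agree for all $u\in L^2$. Since $|N|\le c[b]_\gamma\eps^{\gamma-1-d}\chi_{\{|x-y|\le2\eps\}}$ and $\gamma-1=-2\sigma$, we obtain
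\[
|\mathbf I_\eps|\le c[b]_\gamma\,\omega_\eps^2 .
\]

To estimate $\mathbf{II}_\eps$, let $v=S^2u$. The field $v\nabla v$ is the gradient of a function in $W^{1,1}$, so $\langle b-b_\eps,v\nabla v\rangle=0$. Thus $\mathbf{II}_\eps=\langle b-b_\eps,F\rangle$ with $F=(u-v)\nabla v$. We have
\begin{align*}
\|u-v\|_2&\le c\,\eps^\sigma\omega_\eps, & \|\delta_h(u-v)\|_2&\le c|h|^\sigma\|u\|_{H^\sigma},\\
\|\nabla v\|_2&\le c\,\eps^{\sigma-1}\omega_\eps, & \|\delta_h\nabla v\|_2&\le c\,\eps^{-1}|h|^\sigma\|u\|_{H^\sigma}.
\end{align*}
Hence $|F|_\sigma\le c\,\eps^{\sigma-1}\omega_\eps\|u\|_{H^\sigma}$, and Lemma \ref{lem:besov} gives
\[
|\mathbf{II}_\eps|\le c[b]_\gamma\,\omega_\eps\|u\|_{H^\sigma}.
\]

By \eqref{eq:integrable} and dominated convergence, the right-hand side of \eqref{eq:mollified} tends to zero as $\eps\to0$. The left-hand side tends to $\frac12\|u(t)\|_2^2+\int_\tau^t\cE^{(t')}(u,u)\d t'$. Therefore $u=0$. \qed

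\begin{thebibliography}{NNSW24}

\bibitem[AD23]{AD23} D. Albritton and H. Dong, \emph{Regularity properties of passive scalars with rough divergence-free drifts}, Arch. Ration. Mech. Anal. 247 (2023).

\bibitem[Aro67]{Aro67} D. G. Aronson, \emph{Bounds for the fundamental solution of a parabolic equation}, Bull. Amer. Math. Soc. 73 (1967).

\bibitem[AN26]{AN26} P. Auscher and L. Niebel, \emph{Existence and upper bounds of fundamental solutions to kinetic equations with rough non-local diffusion}, arXiv:2610.06214.

\bibitem[BJ07]{BJ07} K. Bogdan and T. Jakubowski, \emph{Estimates of heat kernel of fractional Laplacian perturbed by gradient operators}, Comm. Math. Phys. 271 (2007).

\bibitem[BSV17]{BSV17} M. Bonforte, Y. Sire and J. L. V\'azquez, \emph{Optimal existence and uniqueness theory for the fractional heat equation}, Nonlinear Anal. 153 (2017).

\bibitem[CV10]{CV10} L. Caffarelli and A. Vasseur, \emph{Drift diffusion equations with fractional diffusion and the quasi-geostrophic equation}, Ann. of Math. 171 (2010).

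\bibitem[CKS87]{CKS87} E. Carlen, S. Kusuoka and D. Stroock, \emph{Upper bounds for symmetric Markov transition functions}, Ann. Inst. H. Poincar\'e Probab. Statist. 23 (1987).

\bibitem[CDS26]{CDS26} F. M. Cassanello, F. De Filippis and C. Stanko, \emph{No time gap in Harnack inequalities for nonlocal doubly nonlinear parabolic equations}, arXiv:2611.39914.

\bibitem[CK03]{CK03} Z.-Q. Chen and T. Kumagai, \emph{Heat kernel estimates for stable-like processes on $d$-sets}, Stochastic Process. Appl. 108 (2003).

\bibitem[CET94]{CET94} P. Constantin, W. E and E. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994).

\bibitem[CW09]{CW09} P. Constantin and J. Wu, \emph{H\"older continuity of solutions of supercritical dissipative hydrodynamic transport equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).

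\bibitem[Dav87]{Dav87} E. B. Davies, \emph{Explicit constants for Gaussian upper bounds on heat kernels}, Amer. J. Math. 109 (1987).

\bibitem[DS18]{DS18} M. Delgadino and S. Smith, \emph{H\"older estimates for fractional parabolic equations with critical divergence free drifts}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).

\bibitem[DL89]{DL89} R. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).

\bibitem[Jak11]{Jak11} T. Jakubowski, \emph{Fractional Laplacian with singular drift}, Studia Math. 207 (2011).

\bibitem[JS20]{JS20} T. Jakubowski and G. Serafin, \emph{Uniform pointwise asymptotics of solutions to quasi-geostrophic equation}, Nonlinearity 33 (2020).

\bibitem[KN09]{KN09} A. Kiselev and F. Nazarov, \emph{A variation on a theme of Caffarelli and Vasseur}, Zap. Nauchn. Sem. POMI 370 (2009).

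\bibitem[LW24]{LW24} N. Liao and M. Weidner, \emph{Time-insensitive nonlocal parabolic Harnack estimates}, arXiv preprint (2024).

\bibitem[LM72]{LM72} J.-L. Lions and E. Magenes, \emph{Non-homogeneous boundary value problems and applications, Vol.~I}, Springer, 1972.

\bibitem[MM13a]{MM13a} Y. Maekawa and H. Miura, \emph{On fundamental solutions for non-local parabolic equations with divergence free drift}, Adv. Math. 247 (2013).

\bibitem[MM13b]{MM13b} Y. Maekawa and H. Miura, \emph{Upper bounds for fundamental solutions to non-local diffusion equations with divergence free drift}, J. Funct. Anal. 264 (2013).

\bibitem[MZ22]{MZ22} S. Menozzi and X. Zhang, \emph{Heat kernel of supercritical nonlocal operators with unbounded drifts}, J. \'Ec. polytech. Math. 9 (2022).

\bibitem[Mey75]{Mey75} P.-A. Meyer, \emph{Renaissance, recollements, m\'elanges, ralentissement de processus de Markov}, Ann. Inst. Fourier 25 (1975).

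\bibitem[Nas58]{Nas58} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. 80 (1958).

\bibitem[NNSW24]{NNSW24} Q.-H. Nguyen, S. Nowak, Y. Sire and M. Weidner, \emph{Potential theory for nonlocal drift-diffusion equations}, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem[Osa87]{Osa87} H. Osada, \emph{Diffusion processes with generators of generalized divergence form}, J. Math. Kyoto Univ. 27 (1987).

\bibitem[Pra26]{Pra26} H. Prasad, \emph{Harnack inequality for parabolic fractional $p$-Laplace equations}, arXiv:2609.15694.

\bibitem[QX19]{QX19} Z. Qian and G. Xi, \emph{Parabolic equations with singular divergence-free drift vector fields}, J. Lond. Math. Soc. 100 (2019).

\bibitem[SSSZ12]{SSSZ12} G. Seregin, L. Silvestre, V. \v{S}ver\'ak and A. Zlato\v{s}, \emph{On divergence-free drifts}, J. Differential Equations 252 (2012).

\bibitem[Sil12]{Sil12} L. Silvestre, \emph{H\"older estimates for advection fractional-diffusion equations}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 11 (2012).

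\bibitem[SVZ13]{SVZ13} L. Silvestre, V. Vicol and A. Zlato\v{s}, \emph{On the loss of continuity for super-critical drift-diffusion equations}, Arch. Ration. Mech. Anal. 207 (2013).

\bibitem[XZ14]{XZ14} L. Xie and X. Zhang, \emph{Heat kernel estimates for critical fractional diffusion operators}, Studia Math. 224 (2014).

\end{thebibliography}

\end{document}
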